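\documentclass[11pt]{amsart}
\usepackage{lmodern,amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\Hdg}{\mathrm{Hdg}_2}

\begin{document}
\title[Lagrangian fibrations and one-cycles]{Lagrangian fibrations and the integral Hodge conjecture for one-cycles on hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the integral Hodge conjecture for one-cycles on every projective hyper-K\"ahler manifold with $b_2\geq 5$. More precisely, all integral Hodge classes in second homology, torsion included, are integral combinations of rational curves. No assumption is made on the dimension or the deformation type. The proof passes through the integral topology of Lagrangian fibrations: a Hodge class of degree one over the base is represented, up to rational curves in the fibers, by a section over a line whose deformations cover a divisor.
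\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Curve classes}
All varieties are complex unless stated otherwise. For a nonsingular projective variety $X$, let
\[
\Hdg(X,\BZ)\subset H_2(X,\BZ)
\]
be the group of classes on which every holomorphic $2$-form integrates to zero. By the two Lefschetz theorems, the classes of algebraic curves generate a subgroup of finite index. The \emph{integral Hodge conjecture for one-cycles} on $X$ is the statement that this index is $1$.

It fails for some hypersurfaces of general type \cite{Ko}. In Kodaira dimension zero both answers occur. Voisin \cite{Vo} proved it for Calabi--Yau threefolds. It fails for certain products of an Enriques surface and an elliptic curve \cite{BO}, and for very general principally polarized abelian varieties of dimension at least~$4$ \cite{EGS}.

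\subsection{Hyper-K\"ahler manifolds}
A \emph{hyper-K\"ahler manifold} is a simply connected compact K\"ahler manifold whose holomorphic $2$-forms are the multiples of a symplectic form $\sigma$. Our main result concerns this third type of factor in the Beauville--Bogomolov decomposition.

\begin{thm}\label{main}
Let $X$ be a projective hyper-K\"ahler manifold with $b_2(X)\geq 5$. Then $\Hdg(X,\BZ)$ is generated by classes of rational curves. In particular, the integral Hodge conjecture for one-cycles holds on $X$.
\end{thm}

For $K3$ surfaces this is classical, so we write $\dim X=2n$ and assume $n\geq 2$. Mongardi and Ottem \cite{MO} treated the $K3^{[n]}$ and generalized Kummer types, using explicit curves and the known monodromy groups. Our argument uses no model of $X$, and nothing about its lattice beyond the rank and signature. It covers all known examples, which have $b_2\geq 7$. To our knowledge the theorem is new already for the two types of O'Grady. The hypothetical cases $b_2=3,4$ are not settled here.

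\subsection{Lagrangian fibrations}
Shen and Yin \cite{SY} showed that the rational topology of a Lagrangian fibration determines the Hodge numbers of its total space. We deduce Theorem \ref{main} from an integral statement about such fibrations.

A uniruled prime divisor $D\subset X$ is covered by a unique family of rational curves, its \emph{rulings}. We write $r_D\in H_2(X,\BZ)$ for their class. A Lagrangian fibration is called \emph{irreducible} if the preimage of every prime divisor is irreducible.

\begin{thm}\label{fib}
Let $\pi:M\to\BP^n$ be an irreducible Lagrangian fibration of a projective hyper-K\"ahler manifold. Let $\gamma\in\Hdg(M,\BZ)$ have degree $1$ over $\BP^n$. Then
\[
\gamma=r_D+\sum_i a_i\,r_{D_i},\qquad a_i\in\BZ,
\]
where the rulings of $D$ map isomorphically to lines, and the rulings of the $D_i$ are contracted by $\pi$. Hence, if one such $\gamma$ exists, the rulings of uniruled divisors generate $\Hdg(M,\BZ)$.
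\end{thm}

The possible failure of the conjecture on the abelian fibers does no harm. Their whole second homology becomes a combination of rational curves inside $M$; see Proposition \ref{vertical}.

\subsection{Applications}
We record two consequences of Theorem \ref{main}. Let $q$ be the Beauville--Bogomolov form. For $\alpha\in H^2(X,\BQ)$ put $\alpha^\vee=q(\alpha,-)\in H_2(X,\BQ)$.

\begin{cor}\label{cor}
Let $X$ be as in Theorem \ref{main}.
\begin{enumerate}
\item[(a)] Suppose that $\gamma\in H_2(X,\BZ)$ is rationally a positive multiple of $L^\vee$ with $L$ ample. Then $m\gamma$ is a sum of classes of rational curves for every sufficiently large integer $m$.
\item[(b)] Suppose that $X$ is defined over a finitely generated field $K\subset\BC$. Then for every prime $p$, the classes of curves span over $\BZ_p$ all elements of $H^{4n-2}(X_{\overline K},\BZ_p(2n-1))$ with open Galois stabilizer.
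\end{enumerate}
\end{cor}

\subsection{Idea of the proof}
For Theorem \ref{fib} we restrict $\pi$ to a general line. The class $\gamma$ lifts to an integral Hodge class on the preimage, and this class gives a section. The section may sweep out a subvariety of high codimension as the line moves. The main point is that a suitable Mordell--Weil translate sweeps out a divisor.

For Theorem \ref{main} we use two kinds of deformations of a polarized manifold $(X,L)$, both of Picard number $3$. The first kind has many Lagrangian fibrations. Rational curves in their fibers form chains with class proportional to $L^\vee$. Deforming them, we obtain arbitrarily long chains of rulings on a Zariski open set of polarized deformations. This open set contains manifolds of the second kind, to which Theorem \ref{fib} applies up to a birational map. We attach the curves of Theorem \ref{fib} to a long chain and deform the resulting tree back to $X$.

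Several ideas are borrowed. Sections over lines and their evaluation maps were studied by Fu, Wang, and Zheng \cite{FWZ1,FWZ2} in order to bound $b_2$. The computation of $h^{2,0}$ in Lemma \ref{lefschetz}, the conormal relation \eqref{conormal}, and the use of the Radon transform come from \cite{FWZ2}. The deformation theory of rational curves is that of \cite{Ran,CMP}. Adding auxiliary curves to make a stable map rigid goes back to \cite{BHT,LL,CGL} for $K3$ surfaces, and to \cite{MP} for uniruled divisors. Picard lattices without short negative vectors were used in \cite{AV17}.

We also rely on three theorems from recent preprints, stated in Section \ref{inputs}: the SYZ conjecture, the identification of the base with $\BP^n$, and the absence of multiple fibers in codimension one.

\section{Rational curves}\label{sec1}

In this section $X$ is a projective hyper-K\"ahler manifold of dimension $2n$.

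\subsection{Rulings}
A holomorphic $2$-form on a smooth $\BP^1$-fibration is pulled back from the base. Hence rational curves covering a prime divisor $D$ are tangent to the kernel of $\sigma|_D$, which has rank one. The covering family is therefore unique. We write it as
\[
\Sigma_D\xleftarrow{\ p\ }P_D\xrightarrow{\ \nu\ }D .
\]
Here $\Sigma_D$ is nonsingular and quasi-projective of dimension $2n-2$, the map $p$ is a smooth $\BP^1$-fibration, and $\nu$ is birational and normalizes each ruling. We have $\nu^*\sigma=p^*\sigma_D$ with $\sigma_D^{n-1}\neq 0$. For $\alpha\in H^2(X,\BR)$,
\[
\int_D\alpha\,(\sigma\bar\sigma)^{n-1}=(\alpha\cdot r_D)\int_{\Sigma_D}(\sigma_D\bar\sigma_D)^{n-1}.
\]
The Fujiki relation then gives
\begin{equation}\label{dual}
r_D\in\BQ_{>0}\,D^\vee\quad\text{in }H_2(X,\BQ).
\end{equation}
Every point of $D$ lies on a rational curve in $D$, by taking a limit of rulings.

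We fix a countable algebraically closed field $k\subset\BC$ over which $X$, $\sigma$, and the other given data are defined. A complex point of a $k$-variety is \emph{generic} if it lies on no proper $k$-subvariety. We write $k\langle x\rangle$ for the algebraic closure of the field of definition of a point $x$. Since $X$ is not uniruled, each uniruled divisor is swept out by a component of the space of rational curves, and so is defined over $k$. A \emph{generic ruling} is the image of the fiber of $p$ over a generic point of some $\Sigma_D$.

\begin{lem}\label{generic}
Let $R$ be a generic ruling, and let $R'$ be any rational curve through a point $x\in R$.
\begin{enumerate}
\item[(a)] The curve $R'$ is a generic ruling. In particular, the smallest $k$-subvariety containing it is a divisor.
\item[(b)] If $R'\neq R$, then $k\langle R\rangle=k\langle x\rangle=k\langle R'\rangle$.
\end{enumerate}
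\end{lem}

\begin{proof}
Let $R$ rule $D$, and let $y\in P_D$ be a point over $(R,x)$. The $k$-closure $\widetilde Z$ of $y$ dominates $\Sigma_D$. Hence $\sigma^{n-1}$ is nonzero on the $k$-closure $Z$ of $x$.

Spread out $(R',x)$ to a $k$-family of pointed rational curves of which it is a generic member. The pullback of $\sigma$ to this family comes from a form on the base. The $(n-1)$-st power of that form is nonzero, because the marked points dominate $Z$. So $\sigma$ has rank at least $2n-2$ on the variety $D'$ swept out by the family, and its kernel contains the directions of the curves. Thus $\dim D'\geq 2n-1$, so that $D'$ is a divisor and $R'$ is a generic ruling of it.

If $R'\ne R$, then $x$ is not generic in $D$. Otherwise $D'=D$ and $\nu$ would not be birational. Hence $\dim\widetilde Z=2n-2$, and $\widetilde Z$ is generically finite over both $\Sigma_D$ and $Z$. This gives $k\langle R\rangle=k\langle x\rangle$, and (b) follows by symmetry.
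\end{proof}

\begin{lem}\label{birational}
A birational map $\phi:X'\dashrightarrow X$ of projective hyper-K\"ahler manifolds induces an isomorphism $\Hdg(X',\BZ)\simeq\Hdg(X,\BZ)$ taking classes of rulings to classes of rulings.
\end{lem}

\begin{proof}
On its domain $U$, the map $\phi$ is an open immersion, and both complements have codimension at least $2$. So $H_2(X',\BZ)=H_2(U,\BZ)=H_2(X,\BZ)$, compatibly with $\sigma$. It suffices to show that a generic ruling $R'\subset X'$ lies in $U$. Its strict transform $R\subset X$ is a generic ruling.

Resolve $\phi$ over $k$ by blowing up nonsingular centers. If $x\in R'\setminus U$, the fiber over $x$ is rationally chain connected. Its image in $X$ has positive dimension, meets $R$, and lies in $X\setminus\phi(U)$. This contradicts Lemma \ref{generic}(a).
\end{proof}

\subsection{Trees}
\begin{defn}
A \emph{tree of rulings} is a nonconstant genus $0$ stable map $f:C\to X$ with the following properties.
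\begin{enumerate}
\item[(i)] Each noncontracted component normalizes a generic ruling.
\item[(ii)] Each contracted component meets exactly three other components, none of them contracted.
\item[(iii)] The noncontracted branches meeting at a node, or meeting the same contracted component, have pairwise distinct images as germs.
\end{enumerate}
\end{defn}

\begin{prop}\label{rigid}
Let $f$ be a tree of rulings of class $\beta$.
\begin{enumerate}
\item[(a)] Exactly one component of $\overline M_0(X,\beta)$ passes through $f$. It has dimension $2n-2$, and $f$ is a generic point of it.
\item[(b)] Let $H\subset\mathrm{Def}(X)$ be the smooth hypersurface along which $\beta$ stays Hodge. Each component through $f$ of the relative space of stable maps has dimension $2n-2+\dim H$, and maps onto a neighborhood of $[X]$ in $H$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\CM$ be a component through $f$, with generic point $g$. The locus swept out by $\CM$ is a proper closed $k$-subset of $X$ containing a generic ruling, so it has a divisorial component. Hence the image of $g$ contains a generic ruling. By Lemma \ref{generic} and connectedness, all components of this image are generic rulings, algebraic over the field of definition of any one of them. So the image cycles of the members of $\CM$ form a family of dimension $2n-2$.

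We claim that $f$ is isolated among stable maps with the same image $R=f(C)$. Let $f'$ be a nearby such map. A noncontracted component of $f'$ lifts to the normalization of $R$, and so does the connected subcurve of $C$ to which it specializes. By (iii), that subcurve has only one noncontracted component. Thus the noncontracted components of $f'$ are normalizations of components of $R$. The nodes of $f'$ lie over singular points of $R$, and its contracted components have three special points. There are finitely many such maps, which proves the claim. So $\dim\CM\leq 2n-2$. As $k\langle f\rangle$ has transcendence degree at least $2n-2$, part (a) follows.

For (b) we argue as in \cite{Ran,CMP}. Since $c_1(X)=0$, each component of the space of stable maps over $\mathrm{Def}(X)$ has dimension at least
\[
2n-3+\dim\mathrm{Def}(X)=2n-2+\dim H .
\]
It lies over $H$, and its central fiber has dimension at most $2n-2$ at $f$. So equality holds, and the map to $H$ is open at $f$.
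\end{proof}

\section{Lagrangian fibrations}\label{sec2}

\subsection{Known results}\label{inputs}
Let $M$ be a projective hyper-K\"ahler manifold. We use the following three theorems.
\begin{enumerate}
\item[(L1)] A nontrivial nef line bundle with $q=0$ has a power defining a Lagrangian fibration \cite{EM,OA2}.
\item[(L2)] The base of a Lagrangian fibration is $\BP^n$ \cite{OA1}; see also \cite{Liu}.
\item[(L3)] A Lagrangian fibration $\pi$ has no multiple fibers in codimension one \cite{Ki,KV26}; see also \cite{KOS}. Consequently $\pi^*\mathcal O(1)$ is primitive \cite{KV19}.
\end{enumerate}

For the rest of this section $\pi:M\to\BP^n$ is an irreducible Lagrangian fibration. It is flat, and $R^i\pi_*\mathcal O_M=\Omega^i_{\BP^n}$ by \cite{Mat}. Its discriminant $\Delta$ is a divisor \cite{HO}. Over $U=\BP^n\setminus\Delta$ it is a torsor under an abelian scheme $A$. Let $\Lambda$ be the local system $H_1(M_b,\BZ)$ on $U$, and put $V=\Lambda\otimes\BC$. The polarization identifies $V$ with its dual. The invariants of $\wedge^2V$ have dimension one, by \cite[Theorem 0.4(b)]{SY} in degree $2$, a case due to Matsushita.

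By (L3), the fiber $F_0$ over a general point of a component of $\Delta$ is reduced. By Hwang and Oguiso \cite{HO} it has type $\mathrm I_m$ $(1\leq m\leq\infty)$, II, III, or IV, and the following hold.
\begin{enumerate}
\item[(F1)] Hamiltonian flows give an action of $\BC^{n-1}$ on $F_0$ with discrete stabilizers. The normalization of each component is a $\BP^1$-bundle over a torus on which $\BC^{n-1}$ acts transitively.
\item[(F2)] The local monodromy on $V$ does not have the eigenvalue $-1$. It is unipotent in type I, and otherwise its eigenvalues different from $1$ have order $6$, $4$, or $3$; see \cite[Section 2.2]{FWZ1}.
\end{enumerate}
In particular, the components of $\pi^{-1}(\Delta)$ are uniruled, with rulings contracted by $\pi$. We call these divisors and their rulings \emph{vertical}.

\begin{lem}\label{three}
Let $\varphi:\BP^1\to\BP^n$ be nonconstant with image not contained in $\Delta$, and let $j$ be the inclusion of $\varphi^{-1}(U)$. Then $H^1(\BP^1,j_*\varphi^*V)\neq 0$. In particular, $\varphi^*V$ is nontrivial and $\varphi^{-1}(\Delta)$ has at least three points.
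\end{lem}

\begin{proof}
Let $Y\to\BP^1$ be a nonsingular projective model of the pulled back family. The pullback of $\sigma$ to $Y$ is nonzero, and it vanishes on the general fiber. If $H^1(\BP^1,j_*\varphi^*V)=0$, the kernel of restriction from $H^2(Y,\BC)$ to a general fiber is spanned by components of fibers \cite{Zu}. It then has type $(1,1)$, a contradiction. Finally, $H^1(\BP^1,j_*\varphi^*V)$ vanishes if the local system is trivial or has at most two punctures.
\end{proof}

\subsection{Restriction to a line}
Let $\ell\subset\BP^n$ be a generic line, and let $Y=\pi^{-1}(\ell)$. This is a nonsingular variety of dimension $n+1$. We write $F$ for a nonsingular fiber. For a singular fiber $Y_t$, the specialization map
\begin{equation}\label{pi1}
\pi_1(F)\to\pi_1(Y_t)
\end{equation}
is surjective, since $Y_t$ is reduced and so there is a local section.

\begin{lem}\label{lefschetz}
We have $H_1(Y,\BZ)=0$, and $H_2(Y,\BZ)\to H_2(M,\BZ)$ is surjective. The preimage of $\Hdg(M,\BZ)$ is $\Hdg(Y,\BZ)$.
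\end{lem}

\begin{proof}
Remove from $\BP^n$ a closed subset of codimension $2$ to obtain $\iota:B\hookrightarrow\BP^n$, such that $\Delta\cap B$ is nonsingular and $\pi$ is topologically locally trivial along it with reduced fibers. This does not change the cohomology of $\BP^n$ or $M$ in degrees at most $2$. We may assume $\ell\subset B$.

Take coefficients in $\BZ/p$ with $p$ prime, and put $Q=\tau_{\geq1}R\pi_*\BZ/p$ on $B$. By \eqref{pi1}, the sheaf $R^1\pi_*\BZ/p$ has no sections supported on $\Delta\cap B$. Therefore $Q$ lies in ${}^{\mathfrak p}D^{\geq n+1}$, and so does $R\iota_*Q$. Apply Artin vanishing to the successive complements in a general flag of linear subspaces. We find that
\[
H^i(B,Q)\to H^i(\ell,Q)
\]
is bijective for $i\leq1$ and injective for $i=2$. Now compare the exact sequence
\[
0\to H^1(M)\to H^1(B,Q)\to H^2(\BP^n)\to H^2(M)\to H^2(B,Q)
\]
with its analogue for $Y\to\ell$. It follows that $H^i(M,Y;\BZ/p)=0$ for $i\leq2$ and all $p$. Hence $H_i(M,Y;\BZ)=0$ for $i\leq 2$, which gives the first two claims.

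Since $\Omega^1_{\BP^n}|_\ell=\mathcal O(-2)\oplus\mathcal O(-1)^{n-1}$, we have
\[
h^2(Y,\mathcal O_Y)=h^0(\Omega^2_{\BP^n}|_\ell)+h^1(\Omega^1_{\BP^n}|_\ell)=1 .
\]
So $\sigma|_Y$ spans $H^{2,0}(Y)$, which gives the last claim.
\end{proof}

From now on we assume, as in Theorem \ref{fib}, that $\Hdg(M,\BZ)$ contains a class $\gamma$ of degree $1$. Let $\mathrm{Vert}\subset H_2(Y,\BZ)$ be generated by the vertical rulings lying in $Y$.

\begin{prop}\label{vertical}
For every $t\in\ell$, the image of $H_2(Y_t,\BZ)$ in $H_2(Y,\BZ)$ lies in $\mathrm{Vert}$.
\end{prop}

\begin{proof}
We first show that the spherical classes of a singular fiber $Y_t$ are combinations of rulings. Put $G=\BC^{n-1}$. By (F1), the germ of $Y_t$ at any point $y$ is the product of the germ of $G$ and a curve germ. Each branch of $Y_t$ at $y$ contains exactly one germ of a ruling through $y$, and it is a graph over the corresponding branch of the curve. So the union of these germs is a topological slice for the action.

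Let $\Theta$ be the set of points joined to $y$ by a chain of rulings, topologized as a locally finite union of curves. Then $G\times\Theta\to Y_t$ is a local homeomorphism. The sets $G\Theta$ partition $Y_t$ into open sets, so this map is surjective. The subgroup of $G$ preserving $\Theta$ acts simply transitively on its fibers, so it is a covering. Hence $\pi_2(Y_t)=\pi_2(\Theta)$. As $H_2(\Theta,\BZ)$ is generated by rulings, the assertion follows.

Join a base point of $\ell$ to the singular values by disjoint paths, and let $\Lambda_t\subset H_1(F,\BZ)$ be the kernel of \eqref{pi1}. By Mayer--Vietoris, the complement of a nonsingular fiber in $Y$ has first homology $H_1(F,\BZ)/\sum_t\Lambda_t$. By Lemma \ref{lefschetz} there is a class of degree $1$ in $H_2(Y,\BZ)$, so the Gysin sequence identifies this group with $H_1(Y,\BZ)=0$. Thus $H_2(F,\BZ)$ is generated by the classes $v\wedge w$ with $v$ in some $\Lambda_t$.

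By Hopf's theorem, the quotient of $H_2(Y_t,\BZ)$ by the spherical classes is $\wedge^2\pi_1(Y_t)$. So $v\wedge w$ is spherical in $Y_t$, and $H_2(F,\BZ)$ maps into $\mathrm{Vert}$. The same theorem and \eqref{pi1} show that $H_2(Y_t,\BZ)$ is generated by spherical classes and the image of $H_2(F,\BZ)$.
\end{proof}

\subsection{Sections}
Let $\ell^\circ\subset\ell\cap U$ be a dense open subset, with preimage $Y^\circ$. The Leray spectral sequence gives
\[
0\to H^1(\ell^\circ,\Lambda)\to H_2^{\mathrm{BM}}(Y^\circ,\BZ)\xrightarrow{\deg}\BZ\to0 .
\]
The exponential sequence assigns a class $c(a)\in H^1(\ell^\circ,\Lambda)$ to each continuous section $a$ of $A$. Every class arises in this way, and $c(a)=0$ exactly when $a$ has a continuous logarithm. For a continuous section $s$ of $Y^\circ$ we have $[s+a]=[s]+c(a)$.

\begin{lem}\label{section}
Every $\delta\in\Hdg(Y,\BZ)$ of degree $1$ is congruent modulo $\mathrm{Vert}$ to the class of an algebraic section of $Y\to\ell$.
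\end{lem}

\begin{proof}
Write $d\delta=[Z]$ with $d>0$ and $Z$ an algebraic cycle. Choose $\ell^\circ$ so that $Z$ is finite and \'etale over it. Since $\ell^\circ$ has the homotopy type of a graph, $Y^\circ$ has a continuous section. After a translation its class is $\delta|_{Y^\circ}$, and we take it as the origin.

The fiberwise sum of $Z$ is a continuous section $z$. As $c$ commutes with traces, $c(z)=[Z]-d\delta=0$. Write $z=\exp\lambda$ and put $s=\exp(\lambda/d)$. The points $y\in Y_u$ for which $d\,y-Z_u$ has trivial Albanese image form an algebraic finite \'etale cover of $\ell^\circ$. The map $s$ is a continuous section of this cover, and hence is algebraic. The class $\delta-[s]$ vanishes on $Y^\circ$, so it is supported on finitely many fibers. We conclude by Proposition \ref{vertical}.
\end{proof}

To make the section sweep out a divisor, we need the following fact about planes that need not be general.

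\begin{lem}\label{plane}
Let $\Pi\subset\BP^n$ be any plane containing $\ell$. As $\ell'$ runs through the general lines of $\Pi$, the local system $H^1(\ell',j_*V)$ has nontrivial monodromy.
\end{lem}

\begin{proof}
The local system $V$ has the same monodromy group on $\ell\cap U$, on $\Pi\cap U$, and on $U$. It is semisimple \cite{De}, and it has no invariants by Lemma \ref{lefschetz}. Let $V'$ be a simple summand. Since $\wedge^2V$ has only one invariant line, every simple summand is isomorphic to $V'$ or to its dual.

Let $K$ be the intersection complex of $V'$ on $\Pi$. By Brylinski \cite[Section 5]{Br}, the Radon transforms in perverse degree $0$ are inverse equivalences between perverse sheaves on $\Pi$ and on $\Pi^\vee$, both taken modulo constant sheaves. So the transform of $K$ has a unique nonconstant simple constituent $N$, and $K$ is the unique nonconstant constituent of the transform of $N$.

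The general stalk of the transform of $K$ is $H^1(\ell',j_*V')$. Suppose that its monodromy is trivial. Then $N$ has proper support. This support is not a point, since $K$ is not supported on a line. So $N$ comes from a local system $W$ on an open subset of a curve $C\subset\Pi^\vee$. The stalk of its transform at a general $b\in\Pi$ is
\[
\bigoplus_{y\in C\cap b^\vee}W_y ,
\]
and the constituents of this local system are $V'$ and trivial ones.

If $\deg C\geq2$, a meridian of the dual curve $C^\vee\subset\Pi$ interchanges two summands and has the eigenvalue $-1$. Then $C^\vee\subset\Delta$, and the meridian is conjugate to the one at a point of $\ell\cap C^\vee$. This contradicts (F2). If $C$ is the line dual to a point $o\in\Pi$, then $V'$ is trivial on a general line through $o$. So is $V$, which contradicts Lemma \ref{three}.
\end{proof}

\subsection{Proof of Theorem \ref{fib}}
By Lemmas \ref{lefschetz} and \ref{section}, there is a section $s_0$ over $\ell$ whose class in $M$ is $\gamma$ modulo vertical rulings. Let $N$ be the kernel of $H_2(Y,\BZ)\to H_2(M,\BZ)$. Let $\Gamma$ be the group of algebraic sections $t$ of $A$ over $\ell\cap U$ such that $c(t)$ lies in the image of $N$. It is finitely generated by the Lang--N\'eron theorem. Lemmas \ref{lefschetz} and \ref{section} show that $c(\Gamma)$ is the whole image of $N$. By Proposition \ref{vertical}, each $s\in s_0+\Gamma$ again has class $\gamma$ modulo vertical rulings. We must find one such $s$ which sweeps out a divisor as $\ell$ moves.

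\emph{Step 1. Evaluation maps.} The sections $s_0$ and $\Gamma$ spread out over a variety \'etale over the Grassmannian of lines. Fix $x\in\ell$ generic over $k\langle\ell\rangle$. Restricting to the lines through $x$, we obtain an irreducible variety $T$, \'etale over $\BP(T_x\BP^n)$, with a point $z_0$ corresponding to $\ell$. Evaluation at $x$ gives maps
\[
e_s:T\to M_x\quad(s\in s_0+\Gamma),\qquad e_t:T\to A_x\quad(t\in\Gamma),
\]
with $e_{s+t}=e_s+e_t$. It suffices to find $s$ such that $e_s$ has generic rank $n-1$, for then the sections sweep out a variety of dimension $2n-1$.

The form $\sigma$ identifies $T_x\BP^n$ with the invariant $1$-forms on $M_x$. If $z\in T$ lies over the direction $\xi$, then
\begin{equation}\label{conormal}
(e_s^*\xi)_z=0 .
\end{equation}
Indeed, the pullback of $\sigma$ to the family of sections comes from the parameter space, so its contraction with a tangent vector of a section is zero.

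\emph{Step 2. The rank.} Choose $s$ for which the generic rank $\rho$ of $e_s$ is maximal, and suppose $\rho<n-1$. Let $\Phi$ be the component through $z_0$ of the fiber of $e_s$. Let $E\subset T_x\BP^n$ be the conormal space of $e_s(T)$ at $e_s(z_0)$. Both $\Phi$ and $\BP(E)$ have dimension $n-1-\rho>0$, so $\Phi$ dominates $\BP(E)$ by \eqref{conormal}.

For $t\in\Gamma$ and all $m\in\BZ$, the map $de_s+m\,de_t$ has rank at most $\rho$. The same then holds for all $m\in\BC$. Differentiating at $m=0$, at a point where $de_s$ has rank $\rho$, gives
\[
de_t(\ker de_s)\subset\mathrm{Im}\,de_s .
\]
So every form in $E$ vanishes on $e_t(\Phi)$. This applies to the direction $\xi_0$ of $\ell$. But $[\xi_0]$ is generic over $k\langle x\rangle$, and the abelian subvarieties of $A_x$ are defined over $k\langle x\rangle$. Hence $\xi_0$ vanishes on no nonzero abelian subvariety. It follows that $e_t$ is constant on $\Phi$ for every $t\in\Gamma$.

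\emph{Step 3. The contradiction.} A line in $\BP(E)$ through $[\xi_0]$ is the pencil of lines through $x$ in a plane $\Pi\supset\ell$. Let $\Phi_1\subset\Phi$ be the curve through $z_0$ over this pencil. For a very general line $\ell'$ of the pencil, the pair $(\ell',x)$ is generic over $k$. So a section of $A$ over $\ell'$ is determined by its value at $x$. Since $e_t$ is constant on $\Phi_1$, the sections obtained by spreading out $t$ over $\Phi_1$ depend only on the line. They form a rational section of $A$ over $\Pi$, which is regular on $\Pi\cap U$. Thus $c(t)$ is invariant under the monodromy of lines in $\Pi$.

The group $H^1(\ell,j_*V)$ is a quotient of the degree $0$ part of $H_2(Y,\BC)$ \cite{Zu}. By semisimplicity of monodromy over the Grassmannian, this part is the sum of $N\otimes\BC$ and a space of invariant classes. Hence all of $H^1(\ell,j_*V)$ is invariant under the monodromy of lines in $\Pi$, contradicting Lemma \ref{plane}.

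This proves the formula for $\gamma$. The last assertion follows because the classes of degree $1$ generate $\Hdg(M,\BZ)$. \qed

\section{Polarized deformations}\label{sec3}

\subsection{Setup}\label{setup}
Let $X$ be a projective hyper-K\"ahler manifold with $b_2\geq5$, and let $L$ be an ample class. Choose a polarized family $\CX\to S$ containing $(X,L)$, over a nonsingular irreducible variety, which is the universal polarized deformation at each point. Put
\[
\mathsf A=\{\gamma\in H_2(X,\BZ):\gamma\in\BQ L^\vee\text{ rationally}\}.
\]
This group has rank one and contains the torsion. After a finite \'etale cover it is constant over $S$. For generic $s\in S$ we have $\Hdg(X_s,\BZ)=\mathsf A$.

We recall the description of K\"ahler cones \cite{AV15,Mar}. The hyperplanes orthogonal to the MBM classes of type $(1,1)$ cut the positive cone into chambers. Each chamber is carried, by an integral Hodge isometry, to the K\"ahler cone of a birational hyper-K\"ahler model. A prime divisor with $q<0$ is proportional to an MBM class. As $b_2\geq5$, there is an integer $b$, depending only on the deformation type, such that
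\[
-b\leq q(z)<0
\]
for every primitive MBM class $z$ \cite{AV20}.

Suppose that $h$ defines a Lagrangian fibration and that $h^\perp$ contains no MBM class of type $(1,1)$. Then the fibration is irreducible. Indeed, a component $D$ of the preimage of a prime divisor has $q(D,h)=0$ and $q(D)\geq0$. So $D$ is proportional to $h$, and by connectedness of the fibers it is the whole preimage.

\subsection{Two kinds of fibers}
\begin{lem}\label{kinds}
Each of the following conditions holds for a dense set of $s\in S$.
\begin{enumerate}
\item[(a)] The lattice $\mathrm{NS}(X_s)$ has rank $3$, contains a nonzero isotropic vector, and contains no MBM class.
\item[(b)] The group $\Hdg(X_s,\BZ)$ is generated by classes of rulings.
\end{enumerate}
\end{lem}

\begin{proof}
Start from any fiber. Since $b_2\geq5$, it has real $(1,1)$-classes $h_0,w_0$ with
\[
q(h_0)=0,\quad q(h_0,L)>0,\quad 0\neq w_0\perp\langle L,h_0\rangle .
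\]
By local Torelli, every rational $3$-space containing $L$ and close to $\langle L,h_0,w_0\rangle$ is the rational N\'eron--Severi group of a nearby fiber. By Meyer's theorem the quadric $q=0$ has a rational point, and so it satisfies weak approximation.

(a) Choose a large prime $p\equiv3\pmod4$ modulo which $1,\dots,b$, $q(L)$, and $|\mathrm{disc}\,L^\perp|$ are all squares. The lattice $L^\perp\otimes\BZ_p$ is unimodular of rank at least $4$. If the rank is $4$, the real signature is $(2,2)$, so the discriminant is a square in $\BZ_p$. In all cases there is a totally isotropic direct summand $\langle u_1,u_2\rangle$ of rank $2$.

Choose rational vectors $h,w$ close to $h_0,w_0$ and $p$-adically close to $u_1,u_2$, with $q(h)=0$. Then $L,h,w$ are independent modulo $p$. So every integral $z\in\langle L,h,w\rangle$ satisfies $q(z)\equiv a^2q(L)\pmod p$ for some $a$. This excludes $-b\leq q(z)<0$.

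(b) Choose a primitive isotropic $h$ and an integral $w\perp\langle L,h\rangle$ whose directions are close to those of $h_0$ and $w_0$. Choose $g$ in the dual lattice of $H^2(X,\BZ)$ with $q(g,h)=1$, such that its projection $\bar g$ to $\langle L,h\rangle^\perp$ is not proportional to $w$. For large $m$, there is a nearby fiber $M$ with
\[
\mathrm{NS}(M)_\BQ=\langle L,h,g+mw\rangle .
\]
The class $(g+mw)^\vee$ lifts to an element of $\Hdg(M,\BZ)$ of degree $1$ on $h$.

The image of $\mathrm{NS}(M)\cap h^\perp$ in $h^\perp/h$ lies on the line spanned by $\bar g+mw$. These lines are distinct and converge to the negative line $\BR w$. A small cone around $\BR w$ contains only finitely many lattice vectors with $q\geq-b$. So for large $m$, no MBM class $z\in\mathrm{NS}(M)$ is orthogonal to $h$.

If such a class $z$ is orthogonal to $L+th$ with $t>0$, the Cauchy--Schwarz inequality on the negative definite space $(L+th)^\perp\subset\mathrm{NS}(M)_\BR$ gives
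\[
1\leq q(z,h)^2\leq\frac{b\,q(L,h)^2}{q(L)+2t\,q(L,h)} .
\]
This bounds $t$. Hence $h$ lies in the closure of a chamber, and a Hodge isometry takes it to a primitive nef class $h'$ on a birational model $M'$. By (L1)--(L3), we have $h'=\pi^*\mathcal O(1)$ for a Lagrangian fibration $\pi:M'\to\BP^n$. It is irreducible by Section \ref{setup}, and it has an integral Hodge class of degree $1$. Now apply Theorem \ref{fib} and Lemma \ref{birational}.
\end{proof}

\subsection{Linked divisors}
Let $\CD$ be a nonempty finite set of uniruled prime divisors, and put $P_\CD=\bigsqcup_{D\in\CD}P_D$. A point $y\in P_\CD$ is a \emph{link} if $\nu(y)=\nu(y')$ for some other point $y'\in P_\CD$. We call $\CD$ \emph{linked} if, for each $D\in\CD$, the generic fiber of $P_D\to\Sigma_D$ contains at least two links.

By Lemma \ref{generic}, a link on a generic ruling leads to a different branch of a generic ruling. We can leave each ruling through a link other than the one by which we entered. So a linked set gives trees of rulings which are chains of any length.

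\begin{prop}\label{linked}
There is a dense Zariski open set $S'\subset S$ over which every fiber has a linked set of divisors. The classes of their rulings lie in $\mathsf A$, and are represented by genus $0$ stable maps on every fiber of $\CX\to S$.
\end{prop}

\begin{proof}
The linking condition is constructible and the space of stable maps is proper. So it suffices to find a linked set on a generic fiber.

\emph{Step 1. An infinite chain.} Let $M=X_{s_0}$ be as in Lemma \ref{kinds}(a). Its ample cone is the positive cone of $\mathrm{NS}(M)_\BR$, and the rational isotropic rays are dense in the boundary. Choose isotropic nef classes $h_1,\dots,h_m$ such that every open half-plane of
\[
E=\mathrm{NS}(M)_\BR/\BR L
\]
bounded by a line through $0$ contains the images of at least two of them. They define irreducible Lagrangian fibrations $\pi_i$, with discriminants $\Delta_i$. We take $k$ so that $\CX\to S$, $s_0$, and the $\pi_i$ are defined over $k$.

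By \eqref{dual}, a vertical ruling of $\pi_i$ is a positive multiple of $h_i^\vee$. So a generic one, $R$, is not contracted by $\pi_j$ for $j\neq i$, and is not contained in $\pi_j^{-1}(\Delta_j)$. By Lemma \ref{three}, at least three points of its normalization map into $\pi_j^{-1}(\Delta_j)$. By Lemma \ref{generic}, each of them lies on a generic vertical ruling of $\pi_j$.

We can therefore build an infinite chain $R_1,R_2,\dots$ of generic vertical rulings. The normalization of $R_a$ carries distinct points $y_a^-$ and $y_a^+$, and $y_a^+,y_{a+1}^-$ have the same image $x_a\in M$. At each step we may prescribe the next fibration, provided that it differs from the present one.

Identify homology with cohomology by $q$, and fix a Euclidean norm on $E$. Let $v_a\in E$ be the image of $[R_1]+\dots+[R_a]$. By compactness there is $\epsilon>0$ such that for every $v\in E$, at least two indices $j$ satisfy $\langle v,h_j\rangle\leq-\epsilon|v|$. At each step we choose such an index for $v=v_a$. Only finitely many classes $[R_a]$ occur, so
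\[
|v_{a+1}|^2\leq|v_a|^2-c_1|v_a|+c_2
\]
for some constants $c_1,c_2>0$. Hence $(v_a)$ is bounded, and the partial sums take finitely many values modulo $\mathsf A$.

\emph{Step 2. A periodic segment.} Let $D_a$ be the divisor ruled by $R_a$. By Lemma \ref{generic}(b), the point $x_a$ is generic in a component of $D_a\cap D_{a+1}$. The same lemma shows that only countably many rational curves pass through $x_a$. So $x_a$ has finitely many preimages in $P_{D_a}$ and in $P_{D_{a+1}}$. Consequently the pairs
\[
(y_a^+,y_{a+1}^-)\in P_{D_a}\times P_{D_{a+1}}
\]
fall into finitely many orbits of $\mathrm{Aut}(\BC/k)$.

We can thus find $a<a'$ and $\theta\in\mathrm{Aut}(\BC/k)$ taking the $a$-th pair to the $a'$-th, such that the chain
\[
f:\ \widetilde R_{a+1}\cup\dots\cup\widetilde R_{a'}\to M
\]
has class $\beta\in\mathsf A$. It is a tree of rulings. The conjugate chain $\theta f$ begins with $(R_{a'+1},y^-_{a'+1})$, and $\theta^{-1}f$ ends with $(R_a,y_a^+)$.

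\emph{Step 3. Deformation.} Let $\FM$ be the union of the components of $\overline M_0(\CX/S,\beta)$ through $f$. They are defined over $k$, so they are also the components through $\theta^{\pm1}f$. By Proposition \ref{rigid}, each has dimension $2n-2+\dim S$ and dominates $S$.

Consider the evaluation map from the universal curve over $\FM$ to $\CX$, near the point $(\theta f,y^-_{a'+1})$. It is finite there. Indeed, by Proposition \ref{rigid}(a) the central fiber of $\FM$ is quasi-finite over $\Sigma_{D_{a'+1}}$ at $\theta f$, and $\nu^{-1}(x_{a'})$ is finite. The image of this germ is therefore an analytic hypersurface $\CB\subset(\CX,x_{a'})$, with $\CB\cap M\subset D_{a'+1}$.

A local equation of $\CB$ has an isolated zero on the disc of $f$ around $y_{a'}^+$. By Hurwitz's theorem, it has an isolated zero on the corresponding disc of every $g\in\FM$ near $f$. At that point $g$ meets a different branch of a member of $\FM$ in the same fiber. Using $\theta^{-1}f$, we get a second such point near $y_{a+1}^-$.

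Now let $g$ be a generic point of a component of $\FM$, chosen near $f$, and lying over $s\in S$. The finiteness above shows that this component sweeps out a divisor in $\CX$. By Lemma \ref{generic} over $k\langle s\rangle$, the image of $g$ consists of generic rulings of $X_s$. No component of $g$ is a multiple cover, since $g$ would then move with fixed image and $\overline M_0(X_s,\beta)$ would have dimension greater than $2n-2$ at $g$.

The domain of $g$ is a partial smoothing of the domain of $f$. So it is a chain, with distinct branches at each node. Counting the nodes and the two points found above, each component has two distinct points at which it meets a different branch of a member $g'$ of $\FM_s$. The image of $g'$ also consists of generic rulings, so $g'$ is a generic point of a component of $\FM_s$. These properties are invariant under $\mathrm{Aut}(\BC/k)$, and so they hold for all generic points of $\FM$. The divisors swept out by the generic members of $\FM_s$ therefore form a linked set.
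\end{proof}

\section{The integral Hodge conjecture and applications}

\subsection{Proof of Theorem \ref{main}}
Every element of $\Hdg(X,\BZ)$ is a difference of two classes which are rationally positive multiples of duals of ample classes. So we may fix an ample class $L$ and keep the notation of Section \ref{setup}. Let $\mathsf G\subset\mathsf A$ be the subgroup of classes which are integral combinations of rational curves on every fiber of $\CX\to S$. We must show that $\mathsf G=\mathsf A$.

By Proposition \ref{rigid}(b) and properness of the space of stable maps, we have the following criterion:
\begin{equation}\label{criterion}
\text{a class in $\mathsf A$ represented by a tree of rulings on one fiber lies in $\mathsf G$.}
\end{equation}

Choose a fiber $M$ over $S'$ satisfying Lemma \ref{kinds}(b). Let $\CD$ be the linked set on $M$ given by Proposition \ref{linked}. Then $r_D\in\mathsf G$ for $D\in\CD$. We fix one of these classes and call it $\beta$.

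Let $L'$ be any ample class on $M$, and apply Proposition \ref{linked} to $(M,L')$. A generic polarized deformation contains a uniruled divisor with class proportional to $L'$. Its limit on $M$ has uniruled components. By \eqref{dual}, the cone spanned by the rulings on $M$ contains $L'^\vee$. As $L'$ is arbitrary, this cone contains $\beta$ in its interior in $\Hdg(M,\BZ)\otimes\BR$.

We can therefore choose uniruled prime divisors $D_1,\dots,D_m$ whose rulings generate $\Hdg(M,\BZ)$, together with a relation
\[
a_0\beta=\sum_{i=1}^ma_i\,r_{D_i},\qquad a_0,\dots,a_m\in\BZ_{>0}.
\]
Let $\delta\in\mathsf A$. After adding a large multiple of $a_0\beta$, it is a nonnegative combination of the $r_{D_i}$. We discard the terms with $D_i\in\CD$, which lie in $\mathsf G$. This gives
\[
\delta\equiv\delta'=r_{E_1}+\dots+r_{E_J}\pmod{\mathsf G},\qquad\delta'\in\mathsf A,
\]
where the $E_j\notin\CD$ are uniruled prime divisors, possibly repeated.

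Take a chain $R_1,\dots,R_{2J+1}$ of generic rulings of members of $\CD$. Each has class a positive multiple of $L^\vee$, so $R_{2j}\cdot E_j>0$. By Lemma \ref{generic}, a point of $R_{2j}\cap E_j$ lies on a generic ruling of $E_j$. Attach the normalization of that ruling to the $2j$-th component of the chain. If the point of attachment is a node, insert a contracted component joining the three branches. This happens at most once for each node, and the three branches are distinct because $E_j\notin\CD$.

The result is a tree of rulings of class $\delta'+\sum_a[R_a]\in\mathsf A$. It lies in $\mathsf G$ by \eqref{criterion}. Hence so do $\delta'$ and $\delta$. \qed

\subsection{Proof of Corollary \ref{cor}}
For (a), apply Theorem \ref{main} to a generic fiber of $\CX\to S$. The classes of rational curves there lie in $\mathsf A$, have positive degree, and generate $\mathsf A$. Since $\mathsf A$ is finitely generated of rank one, the semigroup they generate contains every element of sufficiently large degree. These sums of rational curves specialize to $X$.

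For (b), Andr\'e \cite{An} proved the Tate conjecture for divisors on hyper-K\"ahler varieties with $b_2>3$ over finitely generated fields of characteristic $0$. By hard Lefschetz, the classes with open stabilizer form the saturation of the $\BZ_p$-span of the curve classes. This saturation is $\Hdg(X,\BZ)\otimes\BZ_p$. By Theorem \ref{main} it is spanned by complex curves, and these specialize to cycles over $\overline K$ with the same classes. \qed

\end{document}
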